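# Spin waves in the quantum Heisenberg antiferromagnet: A non-Hermitian derivation of the $1/S$ expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the spin-$S$ Heisenberg antiferromagnet in infinite volume. The spin-wave theory of Anderson, Kubo and Oguchi predicts an expansion of its energy in powers of $1/S$. For two-sublattice models in dimension $d\ge2$, we prove the first four terms: the classical energy, the zero-point energy, and two corrections due to magnon interactions. For $d=1$ we prove the first three. Following the treatment of the Bose gas by Grillakis, Margetis and Sorokanich, we transform the Hamiltonian non-unitarily and obtain a Riccati equation for a pair-excitation kernel. A Lee–Yang property makes this transformation exact and bounds the remainder uniformly in the volume. The energy expansion requires no spectral gap, long-range order or reflection positivity. On $\mathbb Z^d$, $d\geq 2$, we also obtain Anderson's staggered magnetization and magnon dispersion.

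## 1 Introduction

The Heisenberg antiferromagnet is the basic model of magnetic insulators. Since 1952, the main analytical tool for its ground state has been spin-wave theory [2, 15, 18]. Deviations from the Néel state are viewed as Bosons, called magnons, which the Hamiltonian creates in pairs. For the nearest-neighbor model on $\mathbb Z^d$, the predicted energy per bond is

$$-S^2-c_dS-\frac{c_d^2}{4}-\frac{b_1}{S}-\cdots,\qquad c_d=1-\int\sqrt{1-\Gamma_p^2}\,dp,\quad \Gamma_p=\frac1d\sum_{i=1}^d\cos p_i, \tag{1}$$

where the integral is the average over $[-\pi,\pi]^d$. The second term is the zero-point energy of free magnons. The third term, due to Oguchi, and the fourth come from magnon interactions.

The derivation of (1) is formal. Magnons are gapless, so perturbation theory around the free theory gives no error bound that is uniform in the volume. Our goal is to prove (1) in the thermodynamic limit.

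Our results are as follows (see also Sect. 2).

- We write the exact ground state as a non-unitary exponential acting on the Néel state. Each Taylor coefficient of the exponent is bounded uniformly in $S$ and the volume.
- We show that the pair-excitation kernel lies within $O(1/S)$ of the contractive solution of a Riccati equation, if $d\ge2$.
- We prove (1) with error $O(S^{-2}\log S)$ for $d=2$ and $O(S^{-2})$ for $d\ge3$. For $d=1$ we prove its first three terms. The proof covers general finite-range couplings between two sublattices.
- On $\mathbb Z^d$, $d\ge2$, we determine the staggered magnetization up to $O(S^{-1/2})$ and locate the transverse spectral weight.

All these statements concern large $S$. We do not prove the expansion to all orders.

### 1.1 Motivation: Why a non-unitary transformation?

Building on Wu [23], Grillakis, Margetis and Sorokanich [11] conjugate a quadratic Bose Hamiltonian by the exponential of a pair-creation operator. The pair-creation terms cancel when the kernel $k$ obeys the Riccati equation

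$$hk+kh^T+f+k\bar f k=0. \tag{2}$$

They select the physical solution by requiring that $k$ be a contraction, and read the excitation energies from $h+k\bar f$. The terms dropped to reach a quadratic Hamiltonian are not estimated in [11].

We apply this idea to the full spin Hamiltonian, allowing clusters of every size in the exponent. This has two advantages. First, the energy is determined by the quadratic part of the exponent, so no many-body norm has to be computed. Second, the contraction condition has a nonlinear version that the *exact* ground state satisfies. It controls everything omitted from (2).

### 1.2 On related past works

Anderson's bounds [1] and Lieb's classical limit [16] determine the energy up to $O(S)$. Néel order was proved by reflection positivity [9, 17, 13]. Section 6 uses those infrared bounds, together with moment inequalities of the kind discussed by Stringari [20], and contains no new technique. We know of no earlier proof of either interaction term in (1).

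For the ferromagnet, whose ground states are explicit, the free-magnon approximation to the free energy is justified in [6, 7]. Benedikter [4] proved an upper bound containing the first interaction correction. For classical $O(N)$ models, Giuliani and Ott [10] established the low-temperature expansion to all orders.

Several of our ingredients are known. The representation in Sect. 3.1 is that of Dyson and Maleev [8]. Exponential forms of ground states appear in the coupled-cluster approximation [5], and rigorously in the work of Kirkwood and Thomas [14] on gapped systems. Lemma 1 is a version of the Lee–Yang theorem of Asano [3] and Suzuki and Fisher [21], for which we include a proof. Zero-free ground states are also studied in [22]. Our contribution is to use this property to bound the remainder in the Riccati equation, and then to control that equation where its two roots merge.

### 1.3 Notation and terminology

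- We set $n=2S$. The sublattices $A$ and $B$ are two copies of $(\mathbb Z/L\mathbb Z)^d$, and $N=L^d$. In Sects. 2–5, $x\in A$ and $y\in B$.
- The coupling $\gamma:\mathbb Z^d\to[0,\infty)$ has finite support and $\sum_r\gamma(r)=1$. We assume that differences of points in its support generate $\mathbb Z^d$. We write $\gamma_{xy}=\gamma(x-y)$, periodized on the torus.
- The Fourier transform is $\hat f_p=\sum_r f(r)e^{-ip\cdot r}$. The symbol $\int dp$ is the normalized average over the momenta of the torus, or over $[-\pi,\pi]^d$ in infinite volume.
- The constant $C$ and the constants in $O(\cdot)$ depend only on $\gamma$ and $d$.
- A function is *zero-free* if it does not vanish in the open unit polydisc.

### 1.4 Paper organization

Section 2 describes the model and summarizes the results. In Sect. 3 we construct the transformation and derive the Riccati equation. Section 4 establishes the stability of its contractive root. In Sect. 5 we expand the energy. Section 6 treats the magnetization and the magnon spectrum, and Sect. 7 lists open problems.

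## 2 Hamiltonian model, main results, and methodology

Each site carries a spin $\mathbf S$ of size $S$. For a staggered field $0\le\eta\le1$, let

$$H=\sum_{x,y}\gamma_{xy}\,\mathbf S_x\cdot\mathbf S_y-S\eta\Big(\sum_xS_x^3-\sum_yS_y^3\Big). \tag{3}$$

Let $E$ be its lowest eigenvalue. By the usual boundary estimate, $e(S,\eta)=\lim_{L\to\infty}E/N$ exists. It is concave in $\eta$, with Lipschitz constant $2S^2$.

The hypercubic and honeycomb models are special cases, and $e$ is then the energy per bond. For $\mathbb Z^d$, one identifies $A$ with the even sublattice and takes $\gamma=1/(2d)$ on the bonds.

### 2.1 Riccati equation for the pair-excitation kernel

Define

$$\omega_p=\sqrt{(1+\eta)^2-|\hat\gamma_p|^2},\qquad k^0_p=\frac{\hat\gamma_p}{1+\eta+\omega_p},\qquad g_p=\frac{\overline{\hat\gamma_p}}{2\omega_p},\qquad I=\int\frac{dp}{\omega_p}. \tag{4}$$

The function $k^0$ is the contractive root of $\overline{\hat\gamma}k^2-2(1+\eta)k+\hat\gamma=0$. This is (2) in momentum space, with $h=1+\eta$ and $f=-\gamma$.

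The assumption on $\gamma$ gives $1-|\hat\gamma_p|^2\ge|p|^2/C$ on $[-\pi,\pi]^d$. Hence

$$|p|+\sqrt\eta+|1-k_p^0|\le C\omega_p,\qquad \omega_p\le2,\qquad I\ge\tfrac12. \tag{5}$$

In infinite volume, $I\le C$ for $d\ge2$, and $I\le C\log(2/\eta)$ for $d=1$. Theorem 1 (Sect. 4) states that the exact kernel differs from $k^0$ by at most $CI/S$.

### 2.2 Expansion of the ground state energy

Set

$$c(\eta)=\int(1+\eta-\omega_p)\,dp,\qquad b(\eta)=\sum_r\gamma(r)\left(\int\frac{\operatorname{Re}\big(\overline{\hat\gamma_p}e^{-ip\cdot r}\big)-1-\eta+\omega_p}{2\omega_p}\,dp\right)^2. \tag{6}$$

Our main result, Theorem 2 (Sect. 5), states that for $d\ge2$, uniformly in $\eta\in[0,1]$,

$$e(S,\eta)=-S^2(1+2\eta)-c(\eta)S-b(\eta)-\frac{b_1(\eta)}S+O\Big(\frac{\log 2S}{S^2}\Big). \tag{7}$$

The coefficient $b_1$ is a convergent integral, given in (23).

On $\mathbb Z^d$ at $\eta=0$, the integral in $b$ is the same for all bonds. Averaging over the bonds replaces its numerator by $\omega_p-\omega_p^2$. Thus $c(0)=c_d$ and $b(0)=c_d^2/4$, and (7) becomes (1).

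### 2.3 Magnetization and magnon spectrum

Theorem 3 (Sect. 6) states that on $\mathbb Z^d$, $d\ge2$, the spontaneous staggered magnetization is

$$m=S-\Delta_d+O(S^{-1/2}),\qquad \Delta_d=\frac12\int\Big[(1-\Gamma_p^2)^{-1/2}-1\Big]dp .$$

Here $\Delta_2\approx0.197$ is Anderson's constant. The theorem also shows that the transverse spectral weight concentrates at the magnon frequency.

## 3 Non-unitary transformation of the Hamiltonian

In this section we derive exact equations for the logarithm of the ground state. Throughout Sects. 3 and 4, $L$ is finite and $0<\eta\le1$.

### 3.1 Polynomial representation

Identify the Hilbert space with the polynomials of degree at most $n$ in each of the variables $z_x$ and $w_y$. The monomials are orthogonal, with $\|z_x^j\|^2=\|w_y^j\|^2=\binom nj^{-1}$. Write $\partial_x=\partial/\partial z_x$ and $\partial_y=\partial/\partial w_y$. The spins act by

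$$\begin{aligned}
S_x^3&=S-z_x\partial_x,& S_x^+&=\partial_x,& S_x^-&=z_x(n-z_x\partial_x),\\
S_y^3&=-S+w_y\partial_y,& S_y^-&=-\partial_y,& S_y^+&=-w_y(n-w_y\partial_y).
\end{aligned}$$

The constant $1$ is the Néel state, and $\langle1,\psi\rangle=\psi(0)$. With the abbreviation $u=z_xw_y$, direct multiplication gives

$$\mathbf S_x\cdot\mathbf S_y=-S^2-\tfrac12\Big[(1+u)^2\partial_x\partial_y-n(1+u)(z_x\partial_x+w_y\partial_y)+n^2u\Big]. \tag{8}$$

### 3.2 Exponential form of the ground state and two useful lemmas

**Lemma 1.** *The Hamiltonian $H$ has a zero-free ground state $\psi$ with $\psi(0)=1$. It is invariant under translations and under $(z,w)\mapsto(e^{i\theta}z,e^{-i\theta}w)$.*

*Proof.* Let $\mathcal Z$ consist of the zero-free polynomials in the Hilbert space, together with $0$. This set is closed by Hurwitz's theorem. We first show that $e^{-tH}\mathcal Z\subset\mathcal Z$ for $t\geq0$.

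**Step 1: One bond with $n=1$.** Fix all other variables in the disc, and let $f=f_0+f_1z+f_2w+f_3zw$ be zero-free. By (8), $e^{-t\mathbf S_x\cdot\mathbf S_y}f$ is a positive multiple of

$$F=f+\tau(f_0+f_3)(1+zw),\qquad\tau=\tfrac12(e^t-1)\ge0 .$$

For $|z_0|<1$, define

$$\tilde f(\xi,\sigma)=(1+\bar z_0\xi)(1-z_0\sigma)\,f\Big(\frac{z_0+\xi}{1+\bar z_0\xi},\frac{\sigma-\bar z_0}{1-z_0\sigma}\Big)=\tilde f_0+\tilde f_1\xi+\tilde f_2\sigma+\tilde f_3\xi\sigma .$$

This polynomial is zero-free, and expansion gives $\tilde f_0+\tilde f_3=(1-|z_0|^2)(f_0+f_3)$. Considering $\tilde f(0,\sigma)$ and $\tilde f(\xi,\xi)$, we see that $\tilde f_0\ne0$ and $|\tilde f_2|,|\tilde f_3|\le|\tilde f_0|$.

For $w=(\sigma-\bar z_0)/(1-z_0\sigma)$ with $|\sigma|<1$, we have

$$(1-z_0\sigma)F(z_0,w)=\tilde f_0+\tilde f_2\sigma+\tau(\tilde f_0+\tilde f_3).$$

After division by $\tilde f_0$, the right side has positive real part. Hence $F$ is zero-free.

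**Step 2: The semigroup.** The exponential of the field term multiplies every variable by a number in $(0,1]$, up to a positive overall factor. It therefore preserves $\mathcal Z$. For $n=1$, the claim now follows from the Trotter formula.

For general $n$, replace each variable by $n$ copies, and a polynomial by the multi-affine polynomial, symmetric in these copies, that restricts to it on the diagonal. The Grace–Walsh–Szegő theorem [19] says that this operation preserves the zero-free property. Restriction to the diagonal intertwines the sum of $n$ spins $1/2$ with the spin $S$. The case $n=1$, applied to the enlarged graph, thus gives the claim.

**Step 3: The ground state.** The projection $P=\lim_{t\to\infty}e^{-t(H-E)}$ preserves $\mathcal Z$. Since $\mathcal Z$ contains a neighborhood of $1$, some $\varphi\in\mathcal Z$ has $P\varphi\ne0$. Then $\langle P1,\varphi\rangle=(P\varphi)(0)\ne0$, so $P1$ is nonzero and hence zero-free. Take $\psi=P1/(P1)(0)$. The stated symmetries fix $1$ and commute with $H$. $\square$

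We can therefore write, in the unit polydisc,

$$\psi=e^{nW},\qquad W=W^{(2)}+W^{(4)}+W^{(6)}+\cdots,\qquad W^{(2)}=\sum_{x,y}k(x-y)z_xw_y .$$

Here $W^{(2m)}$ is homogeneous of degree $m$ in $z$ and of degree $m$ in $w$. We call $k$ the *pair-excitation kernel*. Subscripts $x,y$ on $W$ denote derivatives. Let

$$Q=\sum_{x,y}\gamma_{xy}(1+u)^2W_{xy}.$$

**Definition 1.** Put $D_p=\sum_xe^{-ip\cdot x}\partial_x$ and $D'_q=\sum_ye^{iq\cdot y}\partial_y$. The *symbols* of a function $F$, holomorphic near $0$, are

$$F\langle p_1,\dots,p_m;q_1,\dots,q_m\rangle=N^{-1}\big(D_{p_1}\cdots D_{p_m}D'_{q_1}\cdots D'_{q_m}F\big)(0).$$

When the two lists coincide, we write only one. For example, $W\langle p\rangle=\hat k_p$.

**Lemma 2.** *We have $|\hat k_p|\le1$. For $m\le3$, all symbols of $W$ and $Q$ are bounded by an absolute constant.*

*Proof.* As a polynomial in $z_x$, the function $\psi$ has at most $n$ roots, and none lies in the open disc. The same holds in $w_y$. Therefore

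$$|W_x|\le(1-|z_x|)^{-1},\qquad|W_y|\le(1-|w_y|)^{-1}.$$

On $z=0$, $w_y=te^{ip\cdot y}$, the function $W_x$ is bounded by $1$ for $|t|<1$. Its $t$-derivative at $0$ is $\hat k_pe^{ip\cdot x}$, so $|\hat k_p|\le1$.

On the polydisc of radius $1/2$, integration along a ray gives $|W|\le2N$. For fixed $y$, the sum $\sum_x\gamma_{xy}(1+u)^2\partial_xW_y$ is a derivative of $W_y$ in a direction of sup norm at most $25/16$. Since $|W_y|\le4$ on the polydisc of radius $3/4$, Cauchy's estimate gives $|Q|\le25N$ on that of radius $1/2$.

Finally, restrict $W$ and $Q$ to linear combinations of the $2m$ plane waves in Definition 1, with coefficients of modulus at most $1/(2m)$. Cauchy's estimate bounds the symbols. $\square$

### 3.3 Riccati equation for $k$

The equation $e^{-nW}He^{nW}1=E$ says that the transformed Hamiltonian has no pure creation terms. By (8), it is equivalent to

$$\Phi[W]+\frac1nQ=\frac{N\kappa}n,\qquad \frac EN=-S^2(1+2\eta)-S\kappa, \tag{9}$$

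where

$$\Phi[W]=\sum_{x,y}\gamma_{xy}\Big[(1+u)^2W_xW_y-(1+u)(z_xW_x+w_yW_y)+u\Big]-\eta\Big(\sum_xz_xW_x+\sum_yw_yW_y\Big).$$

Evaluation at the origin gives $\kappa=\sum_r\gamma(r)k(r)=\int\overline{\hat\gamma_p}\,\hat k_p\,dp$.

**Degree two.** The quadratic part of $\Phi$ is $z^T[k\gamma^Tk-2(1+\eta)k+\gamma]w$. Hence

$$\overline{\hat\gamma_p}\,\hat k_p^2-2(1+\eta)\hat k_p+\hat\gamma_p=-\frac1nQ\langle p\rangle. \tag{10}$$

Using $\sum_{x,y}\gamma_{xy}\partial_x\partial_y=\int\overline{\hat\gamma_q}D_qD'_q\,dq$, we find

$$Q\langle p\rangle=2\sum_r\gamma(r)k(r)e^{-ip\cdot r}+\int\overline{\hat\gamma_q}\,W\langle p,q\rangle\,dq. \tag{11}$$

**Higher degrees.** For $m\ge2$, the function $W^{(2m)}$ enters the part of $\Phi$ of degree $2m$ through

$$-\sum_x\big((1+\eta-\gamma k^T)z\big)_x\partial_xW^{(2m)}-\sum_y\big((1+\eta-\gamma^Tk)w\big)_y\partial_yW^{(2m)} .$$

These two matrices multiply the plane waves $e^{-ip\cdot x}$ and $e^{ip\cdot y}$, respectively, by

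$$\varepsilon_p=1+\eta-\overline{\hat\gamma_p}\,\hat k_p,\qquad\operatorname{Re}\varepsilon_p\ge0 .$$

The inequality follows from Lemma 2. Consequently, for $m\ge2$,

$$\Big(\sum_i\varepsilon_{p_i}+\sum_j\varepsilon_{q_j}\Big)W\langle\mathbf p;\mathbf q\rangle=V^{(2m)}\langle\mathbf p;\mathbf q\rangle+\frac1nQ\langle\mathbf p;\mathbf q\rangle, \tag{12}$$

where $V^{(2m)}$ is the part of degree $2m$ of $\Phi[W^{(2)}+\dots+W^{(2m-2)}]$. In particular,

$$V^{(4)}=\sum_{x,y}\gamma_{xy}\,z_xw_y\Big[2(kw)_x(k^Tz)_y-z_x(kw)_x-w_y(k^Tz)_y\Big].$$

Insert $z_x=se^{-ip\cdot x}+te^{-iq\cdot x}$ and $w_y=s'e^{ip\cdot y}+t'e^{iq\cdot y}$, and take the coefficient of $sts't'$. This gives

$$V^{(4)}\langle p,q\rangle=2\Big[\hat k_q^2\hat\gamma_{p-q}+\hat k_p^2\hat\gamma_{q-p}+2\hat k_p\hat k_q-2\hat k_q\hat\gamma_p-2\hat k_p\hat\gamma_q\Big]. \tag{13}$$

The forward case of (12) for $m=2$ is

$$2(\varepsilon_p+\varepsilon_q)W\langle p,q\rangle=V^{(4)}\langle p,q\rangle+\frac1nQ\langle p,q\rangle. \tag{14}$$

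## 4 Stability of the contractive solution

Put $\zeta_p=\hat k_p-k_p^0$ and $\delta=\max_p|\zeta_p|$. Since $\varepsilon_p=\omega_p-\overline{\hat\gamma_p}\zeta_p$, equation (10) takes the form

$$(\omega_p+\varepsilon_p)\,\zeta_p=2\omega_p\zeta_p-\overline{\hat\gamma_p}\zeta_p^2=\frac1nQ\langle p\rangle. \tag{15}$$

The two roots of the Riccati equation merge at $p=0$ when $\eta=0$. There, Lemma 2 alone gives only $\zeta=O(n^{-1/2})$. The next theorem improves this bound by showing that $Q\langle p\rangle$ is small for small $p$.

**Theorem 1.** *For all $S$, $L$ and $0<\eta\le1$, we have $\delta\le CI/n$.*

*Proof.* Set $a_p=\omega_p+\delta+1/n$.

**Step 1: The quartic coefficient at small momentum.** By (5),

$$|p|+|1-\hat k_p|+|\varepsilon_p|\le Ca_p .$$

In (13), we may therefore replace $\hat k_p$ by $1$ and set $p=0$ in the factors $\hat\gamma$, at a cost $O(a_p)$. Using (10) at momentum $q$ and Lemma 2, we obtain

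$$V^{(4)}\langle p,q\rangle=2\big(\overline{\hat\gamma_q}\hat k_q^2-\hat\gamma_q\big)+O(a_p)=-4\hat k_q\varepsilon_q+O(a_p).$$

With $X_{pq}=W\langle p,q\rangle+2\hat k_q$, equation (14) yields $(\varepsilon_p+\varepsilon_q)X_{pq}=O(a_p)$.

Now $|\varepsilon_p+\varepsilon_q|\ge\operatorname{Re}\varepsilon_q\ge\omega_q-\delta$, and $X_{pq}$ is bounded by Lemma 2. Hence

$$\omega_q|X_{pq}|\le|\varepsilon_p+\varepsilon_q||X_{pq}|+\delta|X_{pq}|\le Ca_p .$$

**Step 2: The remainder.** The two expressions for $\kappa$ allow us to rewrite (11) as

$$Q\langle p\rangle=2\sum_r\gamma(r)k(r)\big(e^{-ip\cdot r}-1\big)+\int\overline{\hat\gamma_q}\,X_{pq}\,dq .$$

Since $|k(r)|\le1$, Step 1 gives $|Q\langle p\rangle|\le CIa_p$.

**Step 3: Closing the estimate.** Because $\operatorname{Re}\varepsilon_p\ge0$, we have

$$|\omega_p+\varepsilon_p|\ge\omega_p,\qquad|\omega_p+\varepsilon_p|\ge|\omega_p-\varepsilon_p|=|\hat\gamma_p||\zeta_p| .$$

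Also $\omega_p+|\hat\gamma_p|\ge1$ and $|\zeta_p|\le2$. It follows that $\omega_p+|\zeta_p|\le4|\omega_p+\varepsilon_p|$. At a momentum where $|\zeta_p|=\delta$, equation (15) gives

$$\delta(\omega_p+\delta)\le\frac{CI}n\Big(\omega_p+\delta+\frac1n\Big).$$

If $\delta\ge1/n$, this proves the claim. Otherwise the claim follows from $I\ge1/2$. $\square$

**Remark 1.** The smallness of $X_{pq}$ is a Ward identity for rotations of the spins. It reflects the fact that interactions do not open a magnon gap.

## 5 Expansion of the ground state energy

We first derive an exact formula for $\kappa$, and then insert Theorem 1.

### 5.1 Two lemmas

Let $G(r)=\int g_pe^{-ip\cdot r}dp$, which is real. Define

$$\mathcal B[\hat k]=2\sum_r\gamma(r)k(r)G(r)+\frac12\iint g_pg_q\,V^{(4)}\langle p,q\rangle\,dp\,dq .$$

By (13), this is a quadratic polynomial in the function $\hat k$. Denote its derivative at $k^0$ by $\mathcal B'$. Since $|g_p|\le1/\omega_p$ and $\omega_p\le2$,

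$$|\mathcal B'f|\le CI\int\frac{|f_p|}{\omega_p}\,dp,\qquad\big|\mathcal B[\hat k]-\mathcal B[k^0]-\mathcal B'\zeta\big|\le CI^2\delta^2. \tag{16}$$

**Lemma 3.** *In finite volume, for $\eta>0$, we have $\mathcal B[k^0]=2b(\eta)$ and*

$$\kappa=c(\eta)+\frac1n\mathcal B[\hat k]+\int g_p\overline{\hat\gamma_p}\zeta_p^2\,dp+\iint g_pg_q\Big[\frac2n\overline{\hat\gamma_p}\zeta_pW\langle p,q\rangle+\frac1{2n^2}Q\langle p,q\rangle\Big]dp\,dq. \tag{17}$$

*Proof.* Note that $\overline{\hat\gamma}k^0=1+\eta-\omega$. Multiplying (15) by $g_p$ and averaging, we get

$$\kappa-c=\frac1n\int g_pQ\langle p\rangle\,dp+\int g_p\overline{\hat\gamma_p}\zeta_p^2\,dp .$$

Insert (11). The symmetry of $W\langle p,q\rangle$ gives

$$\iint g_p\overline{\hat\gamma_q}\,W\langle p,q\rangle\,dp\,dq=\iint g_pg_q(\omega_p+\omega_q)W\langle p,q\rangle\,dp\,dq .$$

Substituting $\omega=\varepsilon+\overline{\hat\gamma}\zeta$ and using (14) proves (17).

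Next, put $K=\int g_pk_p^0\,dp$. The identity $g(k^0)^2=\hat\gamma/(2\omega)-k^0$ gives

$$\int g_p(k^0_p)^2e^{ip\cdot r}dp=G(r)-k^0(r),$$

where $k^0(r)$ is the inverse Fourier transform of $k^0_p$. Expanding the factors $\hat\gamma$ in (13), we find

$$\mathcal B[k^0]=\sum_r\gamma(r)\Big[2k^0G+2G(G-k^0)+2K^2-4KG\Big](r)=2\sum_r\gamma(r)\big(G(r)-K\big)^2 .$$

The difference $G(r)-K$ is the integral in (6). $\square$

**Lemma 4.** *In infinite volume, $|c(\eta)-c(0)|+|b(\eta)-b(0)|\le C\sqrt\eta$.*

*Proof.* Let $\omega^0$ denote $\omega$ at $\eta=0$. Then $0\le\omega-\omega^0\le\sqrt{3\eta}$, which proves the bound for $c$.

The integrand in $b$ is $\frac12+(\rho_p-\eta)/(2\omega_p)$, where $\rho_p=\operatorname{Re}(\overline{\hat\gamma_p}e^{-ip\cdot r})-1$ satisfies $|\rho_p|\le C(\omega_p^0)^2$. It is thus uniformly bounded. It differs from its value at $\eta=0$ by at most $\eta/\omega+C(\omega-\omega^0)\le C\sqrt\eta$. $\square$

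### 5.2 Expansion theorem and proof

**Theorem 2.**

**(i)** *For all $d$, $S$, $L$ and $0<\eta\le1$, with $c$, $b$ and $I$ computed in finite volume,*

$$\big|E/N+S^2(1+2\eta)+c(\eta)S+b(\eta)\big|\le CI^3/S .$$

**(ii)** *If $d\ge2$, there is a bounded function $b_1$ on $[0,1]$, independent of $S$, such that (7) holds for all $S\ge1$ and $0\le\eta\le1$. If $d\ge3$, the logarithm can be omitted.*

**(iii)** *If $d=1$ and $S\ge1$, then $e(S,0)=-S^2-c(0)S-b(0)+O\big(S^{-1}\log^3 2S\big)$.*

*Proof.* We proceed in four steps.

**Step 1: Parts (i) and (iii).** Insert Lemma 2, Theorem 1 and (16) into (17). This gives

$$\kappa=c+\frac{2b}{n}+O(I^3/n^2).$$

Part (i) follows from (9).

For $d=1$, choose $\eta=S^{-4}$ and let $L\to\infty$, so that $I\le C\log2S$. By Lemma 4 and the Lipschitz bound on $e$, replacing $\eta$ by $0$ costs $O(1/S)$. This proves (iii).

From now on, $d\ge2$. Fix $\eta>0$ and take $L$ so large that $I+\int\omega_p^{-3/2}dp\le C$. Then Theorem 1 gives $|\zeta_p|+|\varepsilon_p-\omega_p|\le C/n$.

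**Step 2: The symbols of $W$ as $S\to\infty$.** Define $W^0\langle p\rangle=k_p^0$. For $m=2,3$, define $W^0\langle\mathbf p;\mathbf q\rangle$ recursively by (12), with $\varepsilon$ replaced by $\omega$ and $Q$ omitted. We consider only lists with $\sum p_i=\sum q_j$, since all other symbols vanish by translation invariance.

Let $\Omega=\sum_i\omega_{p_i}+\sum_j\omega_{q_j}$. Subtract the defining equation for $W^0$ from (12). By Lemma 2, $\Omega(W-W^0)\langle\mathbf p;\mathbf q\rangle$ equals the difference of the two symbols of $V^{(2m)}$, up to $O(1/n)$.

The symbol of $V^{(4)}$ is a fixed polynomial in finitely many values of $\hat\gamma$ and $\hat k$. Hence

$$\big|(W-W^0)\langle\mathbf p;\mathbf q\rangle\big|\le\frac C{n\Omega}\qquad(m=2). \tag{18}$$

Letting $n\to\infty$ with $L$ and $\eta$ fixed shows that these symbols of $W^0$ also obey the bound of Lemma 2.

For $m=3$, we have

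$$\begin{aligned}V^{(6)}=\sum_{x,y}\gamma_{xy}\Big[&W^{(4)}_xW^{(4)}_y+2u\big((kw)_xW_y^{(4)}+(k^Tz)_yW_x^{(4)}\big)\\&+u^2(kw)_x(k^Tz)_y-u\big(z_xW_x^{(4)}+w_yW_y^{(4)}\big)\Big].\end{aligned}$$

Thus $V^{(6)}\langle p,q,q'\rangle$ is a finite sum of products of values of $\hat\gamma$, values of $\hat k$, and symbols of $W^{(4)}$.

Each such symbol of $W^{(4)}$ receives three of the six arguments $p,p,q,q,q',q'$, and so at least two of the three momenta. Its $\Omega$ is therefore at least the median of $\omega_p,\omega_q,\omega_{q'}$. The $\Omega$ of the sixth-order symbol is at least their maximum. Since the product of the maximum and the median is at least $\omega_{q'}(\omega_p+\omega_q)/2$, estimate (18) gives

$$\big|(W-W^0)\langle p,q,q'\rangle\big|\le\frac C{n\,\omega_{q'}(\omega_p+\omega_q)}. \tag{19}$$

As before, it follows that $W^0\langle p,q,q'\rangle$ is bounded.

**Step 3: The symbols of $Q$.** The quartic part of $Q$ is

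$$\sum_{x,y}\gamma_{xy}\Big[W_{xy}^{(6)}+2uW_{xy}^{(4)}+u^2k(x-y)\Big].$$

The first term contributes $\int\overline{\hat\gamma_{q'}}W\langle p,q,q'\rangle\,dq'$ to $Q\langle p,q\rangle$. Expand $\partial_x$ and $\partial_y$ in plane waves in the second term. It contributes four averages over $q'$, each of a bounded coefficient times

$$W\langle p',q';\,p'',\,q'+p'-p''\rangle,\qquad p',p''\in\{p,q\}.$$

The third term is a bounded linear combination of finitely many values $k(r)$.

Define $Q^0\langle p\rangle$ and $Q^0\langle p,q\rangle$ by (11) and by these expressions, with $W^0$ in place of $W$. Both are bounded. From (18), (19) and $I\le C$, we obtain

$$\big|(Q-Q^0)\langle p\rangle\big|\le\frac Cn,\qquad\big|(Q-Q^0)\langle p,q\rangle\big|\le\frac C{n(\omega_p+\omega_q)}. \tag{20}$$

Put $k_p^1=Q^0\langle p\rangle/(2\omega_p)$. By (15) and (20), $|n\zeta_p-k_p^1|\le C/(n\omega_p)$. Since $|n\zeta_p|\le C$, letting $n\to\infty$ shows that $|k_p^1|\le C$. Therefore

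$$|n\zeta_p-k_p^1|\le C\min\Big\{1,\frac1{n\omega_p}\Big\}. \tag{21}$$

**Step 4: The limits.** In (17), expand $\mathcal B$ by (16), and replace $n\zeta$, $W$, $Q$ by $k^1$, $W^0$, $Q^0$. By (18), (20) and (21),

$$\kappa=c+\frac{2b}n+\frac{4b_1}{n^2}+O\left(\frac1{n^2}\int\min\Big\{\frac1{\omega_p},\frac1{n\omega_p^2}\Big\}dp+\frac1{n^3}\iint\frac{dp\,dq}{\omega_p\omega_q(\omega_p+\omega_q)}\right), \tag{22}$$

where

$$4b_1=\mathcal B'k^1+\int g_p\overline{\hat\gamma_p}(k_p^1)^2\,dp+\iint g_pg_q\Big[2\overline{\hat\gamma_p}k_p^1\,W^0\langle p,q\rangle+\tfrac12Q^0\langle p,q\rangle\Big]dp\,dq. \tag{23}$$

The double integral in (22) is at most $(\int\omega_p^{-3/2}dp)^2\le C$.

Let $L\to\infty$ with $S$ and $\eta>0$ fixed. All functions in (22) and (23) are built from $\hat\gamma$ and $\omega$, and are continuous in the momenta. The averages thus converge to integrals, and the bounds on $k^1$, $W^0$, $Q^0$ persist. By (5), the first integral in (22) is then $O(n^{-1}\log n)$ for $d=2$ and $O(n^{-1})$ for $d\ge3$. Together with (9), this proves (7) for $\eta>0$.

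Finally, let $\eta\downarrow0$. The symbols of $W^0$ are bounded and converge almost everywhere, so the same holds for $Q^0$ and $k^1$. The weights $g_p$ are dominated by the integrable function $C/|p|$. Hence $b_1(\eta)$ converges to the value of (23) at $\eta=0$. Continuity of $e$ and Lemma 4 complete the proof. $\square$

**Remark 2.** Solving (9) order by order in $1/n$ is Rayleigh–Schrödinger perturbation theory for the Dyson–Maleev Hamiltonian, written for $\log\psi$. Thus $b_1$ is the coefficient of third-order spin-wave theory. For the square lattice it was evaluated numerically in [12].

## 6 Connections to the magnetization and the magnon spectrum

We now specialize to $\mathbb Z^d$, $d\ge2$. On a cubic torus $\Lambda$ of even side, let

$$H^h=\sum_{\langle ij\rangle}\mathbf S_i\cdot\mathbf S_j-h\sum_iT_i^3,\qquad T_i^a=(-1)^iS_i^a .$$

Its limiting ground state energy per site is $\mathcal E(h)=d\,e(S,\eta)$, where $h=2dS\eta$. Put $m(h)=-\mathcal E'(h)$ at points of differentiability. The spontaneous staggered magnetization is $m=\lim_{h\downarrow0}m(h)$.

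Let $\langle\cdot\rangle$ be the normalized trace over the ground space. Define $\hat T_p^a=|\Lambda|^{-1/2}\sum_ie^{-ip\cdot i}T_i^a$, and let $\nu_p^a$ be the spectral measure

$$\int f\,d\nu_p^a=\big\langle(\hat T_p^a)^*f(H^h-\inf H^h)\,\hat T_p^a\big\rangle .$$

Denote its mass by $s_p^a$. The magnon frequency is $\lambda_p=2dS\sqrt{1-\Gamma_p^2}$. We set

$$F=1+2\Delta_d=\int\sqrt{\frac{1+\Gamma_p}{1-\Gamma_p}}\,dp .$$

### 6.1 The infrared bound

We use Gaussian domination [9, 13] in the form

$$\int\lambda^{-1}d\nu_p^a(\lambda)\le\frac1{4d(1-\Gamma_p)}\qquad(p\ne0,\ a=1,2,3). \tag{24}$$

These references state it for $h=0$. Their proof rotates the odd spins by $\pi$ about the second axis, and then allows arbitrary real terms within the two halves of the torus, provided they are mirror images. After this rotation the field is the real, uniform term $-h\sum_iS_i^3$. The proof therefore applies unchanged for $a=1,3$. The case $a=2$ follows by rotation about the third axis.

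### 6.2 Theorem and proof

**Theorem 3.** *Let $d\ge2$ and $S\ge1$.*

**(i)** *We have $|m-S+\Delta_d|\le CS^{-1/2}$.*

**(ii)** *Let $|\Lambda|\to\infty$, and then let $h\downarrow0$ through points of differentiability of $\mathcal E$. With sums over momenta such that $\lambda_p\ne0$,*

$$\liminf\frac1{|\Lambda|}\sum_ps_p^1\ge\frac{SF}2-C\sqrt S,\qquad\limsup\frac1{|\Lambda|}\sum_p\int\frac{(\lambda-\lambda_p)^2}{\lambda\lambda_p}\,d\nu_p^1(\lambda)\le C\sqrt S .$$

*Proof.* **Step 1: Upper bound on $m$.** By concavity, Theorem 2(ii) and Lemma 4,

$$m\le\frac{e(S,0)-e(S,\eta)}{2S\eta}\le S+\frac{c(\eta)-c(0)}{2\eta}+\frac C{S\sqrt\eta}+\frac C{S^2\eta}.$$

Since $\omega-\omega^0\ge\eta/\omega$, we have $(c(\eta)-c(0))/\eta\le1-I$. Moreover,

$$F-I\le C\int\min\{|p|^{-1},\eta|p|^{-3}\}\,dp\le C\sqrt\eta .$$

The choice $\eta=1/S$ gives $m\le S-\Delta_d+CS^{-1/2}$.

**Step 2: The zero mode.** Let $\mu^a=|\Lambda|^{-1}\sum_iT_i^a$, and let $h>0$ be a point of differentiability. In a vector-valued staggered field $\mathbf h$, the limiting energy is $\mathcal E(|\mathbf h|)$, which is differentiable at $(0,0,h)$. By the variational principle, any sequence of states whose energy per site tends to $\mathcal E(h)$ therefore has mean $\boldsymbol\mu$ tending to $(0,0,m(h))$.

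Put $Y=\mu^a-\langle\mu^a\rangle$ and $t=1/(4S)$. Consider the normalized state proportional to $\langle(1+tY)\,\cdot\,(1+tY)\rangle$. Its energy exceeds the minimum by at most $\frac12t^2\langle[Y,[H^h,Y]]\rangle$, which tends to $0$. Its mean of $Y$ is at least $t\langle Y^2\rangle$, because $\|tY\|\le1/2$. Hence $\langle Y^2\rangle\to0$.

Parseval's identity now gives, as $|\Lambda|\to\infty$,

$$S(S+1)=m(h)^2+\frac1{|\Lambda|}\sum_{p\ne0}\big(2s_p^1+s_p^3\big)+o(1). \tag{25}$$

**Step 3: Lower bound on $m$.** The first moment of $\nu_p^a$ is half the expectation of the double commutator $[(\hat T_p^a)^*,[H^h,\hat T_p^a]]$. For a bond $\langle ij\rangle$, this yields

$$\begin{aligned}
\int\lambda\,d\nu_p^1&=-d(1+\Gamma_p)\langle S_i^2S_j^2+S_i^3S_j^3\rangle+\tfrac h2\langle\mu^3\rangle\le d(1+\Gamma_p)S(S+1)+\tfrac{hS}2,\\
\int\lambda\,d\nu_p^3&=-d(1+\Gamma_p)\langle S_i^1S_j^1+S_i^2S_j^2\rangle\le d(1+\Gamma_p)\big\langle(S_i^1)^2+(S_i^2)^2\big\rangle .
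\end{aligned} \tag{26}$$

Combine (24) and the first line of (26) by the Cauchy–Schwarz inequality. In the limits of part (ii),

$$\limsup\frac1{|\Lambda|}\sum_{p\ne0}2s_p^1\le\Big(S+\frac12\Big)F .$$

By Step 2, this also bounds $\limsup\langle(S_i^1)^2+(S_i^2)^2\rangle$. The second line of (26) and (24) then give

$$\limsup\frac1{|\Lambda|}\sum_{p\ne0}s_p^3\le C\sqrt S .$$

Thus (25) implies $m^2\ge S^2-2S\Delta_d-C\sqrt S$. Since $m\ge0$, part (i) follows.

**Step 4: The spectrum.** Insert Step 1 and the bound on $s^3$ into (25). This proves the first inequality in (ii), since the omitted momentum $(\pi,\dots,\pi)$ contributes $o(1)$ by (24) and (26).

For the second inequality, write the integrand as $\lambda/\lambda_p+\lambda_p/\lambda-2$. By (24) and (26), its integral is at most

$$\Big(S+\frac12\Big)\sqrt{\frac{1+\Gamma_p}{1-\Gamma_p}}+\frac{hS}{2\lambda_p}-2s_p^1 .$$

Average over $p$, take the limits, and use the first inequality. $\square$

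## 7 Conclusion

For the antiferromagnet, the non-unitary pair-excitation transformation can be carried out on the full Hamiltonian. The Lee–Yang property places the exact kernel on the contractive branch of the Riccati equation and bounds the remainder. A Ward identity then controls the gapless modes, and the first four terms of the spin-wave series follow.

Three problems remain open here. The first is the expansion to all orders, which seems to require Ward identities for all the higher symbols. The second is Néel order for general $\gamma$. Our energy expansion needs no reflection positivity, but our lower bound on $m$ does. The third is the extension to frustrated couplings, to which Lemma 1 does not apply.
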